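\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\fr}{\mathfrak f}
\newcommand{\MC}{\textsc{Max CSP}}
\newcommand{\MCk}{\textsc{Max CSP}(\F)\text{-}k}
\newcommand{\cl}[1]{\mathbf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bit}{\mathrm{bit}}

\title{The approximability of {\sc Max CSP} with a prescribed\\ number of occurrences: a two-way PCP theorem}
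\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum constraint satisfaction problem ({\sc Max CSP}) asks for an
assignment of values from a finite domain that satisfies as many of the given
constraints as possible. In the presence of fixed-value constraints, each such
problem is known to be either exactly solvable in polynomial time or
$\cl{APX}$-complete, already for some constant bound on the number of
occurrences of a variable. We show that, for general constraints and any
prescribed bound $k\ge2$, the approximability of {\sc Max CSP} is as varied as
$\cl{NP}$ search itself. For every $\cl{NP}$ search problem $R$ we construct a
finite set of predicates such that satisfying all constraints of an arbitrary
instance with at most $k$ occurrences per variable reduces to $R$, while $R$
reduces to satisfying a $1-\eps$ fraction of the constraints of a satisfiable
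instance. If $R$ is total, then every instance is satisfiable. Thus every
problem in $\cl{TFNP}$, for example integer factoring, is equivalent to
approximating one fixed {\sc Max CSP}. The proof rests on a form of gap
amplification that can be undone on arbitrary instances and that maps a single
finite system of constraints to itself.
\end{abstract}

\section{Introduction and Related Work}

\subsection{Background}

Constraint satisfaction problems are a standard testing ground for the theory of
approximation. One fixes a finite list of allowed constraint types and asks how
well the resulting optimization problem can be approximated. The answers found
so far fall into very few classes.

\begin{definition}[{\sc Max CSP} with $k$ occurrences]
Let $\F$ be a finite set of predicates on a finite set $D$. An instance of
$\MC(\F)$ is a list of constraints $f(x_{i_1},\ldots,x_{i_m})$ with $f\in\F$,
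and the goal is to assign values from $D$ to the variables so that the number of
satisfied constraints is maximum. The problem $\MCk$ is the restriction to
instances in which every variable fills at most $k$ argument positions in total.
An instance is \emph{satisfiable} if some assignment satisfies all its
constraints.
\end{definition}

For $|D|=2$, every problem $\MC(\F)$ is either exactly solvable in polynomial
time or $\cl{APX}$-complete \cite{Cre,KSTW}. Deineko, Jonsson, Klasson and
Krokhin \cite{DJKK} proved this dichotomy over all finite domains for sets $\F$
that contain the fixed-value constraints $x=a$. They also showed that their hard
cases stay $\cl{APX}$-complete when the number of occurrences is bounded by a
suitable constant. Thapper and \v{Z}ivn\'y \cite{TZ} later classified exact
solvability for all $\F$, and Raghavendra \cite{Rag} described the optimal
approximation ratios under the Unique Games Conjecture. There is a similar
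picture for satisfiable instances. Jonsson, Krokhin and Kuivinen \cite{JKK}
proved that, on the hard side of the CSP dichotomy \cite{Bul,Zhuk}, it is
$\cl{NP}$-hard to tell satisfiable instances from those in which a constant
fraction of the constraints must fail, again for a suitable bound on
occurrences. Such a gap is called a \emph{hard gap at location~$1$}.

In \cite{DJKK,JKK} the bound is chosen after $\F$. Many familiar problems, such
as matching or optimization on cubic graphs, come with the bound prescribed. The
classification problem posed in \cite{DJKK} then takes the following form.

\begin{problem}\label{prob}
For a given $k\ge2$, describe the possible approximability behaviours of the
problems $\MCk$.
\end{problem}

A prescribed bound is known to create new tractable cases. For two occurrences
they come from delta-matroids \cite{Fed,DF,KKR}. For clauses of a fixed length,
one additional occurrence can turn a problem whose instances are all satisfiable
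into an $\cl{NP}$-complete one \cite{KST}. In these examples the outcome is still
either tractability or full hardness.

\subsection{Results}

We show that no classification into a few classes can be expected in
Problem~\ref{prob}. For every $k\ge2$ and every $\cl{NP}$ search problem $R$,
Theorem~\ref{main} provides a set $\F$ with two properties. With an oracle for
$R$, every satisfiable instance of $\MCk$ can be satisfied completely.
Conversely, $R$ reduces to satisfying all but an $\eps$ fraction of the
constraints of such an instance, where $\eps>0$ depends only on $k$. If $R$ is
total, then all instances are satisfiable. For $k\ge3$, unary and binary
predicates suffice. This has the following consequences for each $k\ge2$.

\begin{itemize}
\item Every problem in $\cl{TFNP}$ is polynomial-time equivalent to
approximating some $\MCk$. In particular, if $\cl{TFNP}\ne\cl{FP}$ and
$\cl{NP}\ne\cl{coNP}$, then some $\MCk$ has no PTAS and is not
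$\cl{APX}$-complete.
\item Every language in $\cl{NP}$ is polynomial-time equivalent to the gap
problem at location $1$ for some $\MCk$. So these gap problems have no dichotomy
unless $\cl P=\cl{NP}$.
\item Unless $\cl P=\cl{NP}$, it is undecidable whether $\MCk$ has a PTAS.
\end{itemize}

Two limits should be stated. Our sets $\F$ have very large domains and do not
contain the fixed-value constraints, so there is no conflict with \cite{DJKK}.
Also, the first consequence uses more than $\cl P\ne\cl{NP}$. We do not know
whether that assumption alone yields a problem $\MCk$ with no PTAS that is not
$\cl{APX}$-complete.

Intermediate problems in $\cl{NP}$ go back to Ladner \cite{Lad}, and Feder and
Vardi \cite{FV} showed that several logical classes slightly larger than CSP
capture all of $\cl{NP}$. Those results concern exact solutions. Intermediate
problems in $\cl{APX}$ are known too \cite{CKST}, and Feige and Jozeph \cite{FJ}
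separated estimating an optimum from finding a good solution, but for general
optimization problems. The result closest to ours is the PCP-for-PPAD statement,
conjectured by Babichenko, Papadimitriou and Rubinstein \cite{BPR} and proved in
a recent preprint \cite{OAI}. It says that satisfying most gates of a
generalized circuit is $\cl{PPAD}$-hard, although Brouwer's theorem guarantees
that all gates can be satisfied. It concerns one class and relies on that
class's existence theorem, whereas our construction applies to every search
problem. We do not use that result. Nor do we recover it, since our predicates
are not circuit gates.

The PCP theorem \cite{ALMSS} by itself gives only the hardness half of our
theorem. The constraints it produces can be wired together in unintended ways,
and the resulting instances are $\cl{NP}$-hard however easy $R$ is. We therefore
rebuild Dinur's gap amplification \cite{Din} so that each step can be reversed
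on \emph{every} instance. An assignment is allowed to switch off the parts of an
instance that are wired incorrectly, and falsely claiming incorrect wiring costs
it a proportional number of constraints. The rules for such claims have to be
amplified in their turn, which makes the construction circular. We resolve the
circularity with a system of constraints that simulates itself.

Several ideas are borrowed. Powering and composition come from \cite{Din}, with
a second moment analysis as in \cite{RS} and assignment testers from
\cite{DR,BGHSV}. Labels that describe coloured neighbourhoods go back to
H\"aggkvist and Hell \cite{HH}. Running a machine on a locally checked grid, and
excusing malformed grids, are familiar from distributed computing
\cite{NS,BBOS}. Self-simulation is inspired by the fixed-point tilings of
Durand, Romashchenko and Shen \cite{DRS}.

Section~\ref{basics} fixes terminology. Section~\ref{tech} develops reversible
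gadget reductions, and Section~\ref{amp} applies them to gap amplification. The
main theorem is proved in Section~\ref{mainsec}, and its consequences are derived
in Section~\ref{appl}. Two technical lemmas are proved in the appendices.

\section{Basics of approximability}\label{basics}

We use the standard notions of \cite{Aus}. A solution of a maximization problem
is \emph{$r$-approximate} if its value is at least $1/r$ times the optimum. The
problem is in $\cl{PO}$ if an optimal solution can be found in polynomial time.
It is in $\cl{APX}$ if an $r$-approximate solution can be found in polynomial
time for some fixed $r$, and it has a \emph{PTAS} if this is possible for every
fixed $r>1$. Every problem $\MC(\F)$ is in $\cl{APX}$. Completeness for
$\cl{APX}$ refers to $AP$-reductions. We need only that such a reduction turns
optimal solutions into $(1+o(1))$-approximate ones.

\begin{definition}[search problems]
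An \emph{$\cl{NP}$ search problem} is a polynomial-time relation $R(x,y)$ with
$|y|$ polynomially bounded in $|x|$. The task is to find a \emph{witness} $y$
for a given $x$, or to report that there is none. The set of all $x$ that have a
witness is $L_R$. The problem is \emph{total} if every $x$ has a witness. The
total problems form the class $\cl{TFNP}$ \cite{MP}.
\end{definition}

An oracle for $R$ may return any witness. We use two standard tools, on which
the proof in \cite{Din} is also based.

\begin{theorem}[expanders; see \cite{HLW,Din}]\label{expander}
There is a constant $d\ge2$ such that, for every $m$, one can construct in time
polynomial in $m$ a list of $d$ permutations of $[m]=\{1,\ldots,m\}$ with the
following property. The average of these permutations and their inverses has
norm at most $1/40$ on functions of mean zero.
\end{theorem}

In the graph of these permutations, a set $Z$ spans at most
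$d|Z|(|Z|/m+1/40)$ edges. Hence, if $|Z|\le m/2$, at least $|Z|$ edges join $Z$
to its complement.

\begin{theorem}[assignment testers \cite{DR,BGHSV,Din}]\label{tester}
There are a finite alphabet $\Sigma_0\supseteq\{0,1\}$ and $\eps_0>0$ with the
following property. From any non-empty $\Phi\subseteq\{0,1\}^m$ one can compute
a list of binary constraints over $\Sigma_0$, on $m$ input variables and some
auxiliary variables, such that every element of $\Phi$ extends to a satisfying
assignment, and every assignment whose input part is a Boolean vector at
relative distance $\delta$ from $\Phi$ violates at least an $\eps_0\delta$
fraction of the list.
\end{theorem}

\section{Reduction techniques}\label{tech}

It is convenient to work with labelled graphs and to return to predicates only
in Lemma~\ref{translate}.

\begin{definition}[network, system]
Let $G$ and $T$ be finite sets of \emph{colours} and \emph{types}. A
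\emph{network} $X$ consists of a finite set $V$ of nodes, a type for each node,
and a partial injective map $v\mapsto vg$ on $V$ for each $g\in G$. If $vg$ is
defined, then $(v,g)$ is an \emph{edge} with tail $v$ and head $vg$. Loops are
allowed. We write $|X|=|V|$.

A \emph{system} over $(G,T)$ consists of a non-empty finite set of labels, a set
of \emph{admissible} labels for each type, and a binary relation on labels for
each choice of a colour, a tail type and a head type.

A \emph{labelling} gives each node an admissible label or leaves it
\emph{blank}. A pair $(v,g)\in V\times G$ is \emph{faulty} if $v$ is blank, or
if it is an edge whose head is blank or whose two labels are not related. The
\emph{error} of the labelling is the fraction of faulty pairs. A \emph{solution}
is a labelling with no faulty pairs.
\end{definition}

\begin{definition}[simulation]
A \emph{simulation} of a system $\cS$ by a system $\cT$ with \emph{shrinkage}
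$\kappa$ consists of polynomial-time algorithms for three tasks.
\begin{enumerate}
\item[(S1)] Map a network $X$ of $\cS$ to a network $X^+$ of $\cT$ that has
$O(|X|)$ nodes and is solvable if $X$ is.
\item[(S2)] Map a labelling of $X^+$ to a labelling of $X$. Their errors will
always be called $\delta$ and $\delta'$, respectively.
\item[(S3)] Map an \emph{arbitrary} network $Y$ of $\cT$ to a network $Y^-$ of
$\cS$ that has at most $\kappa|Y|$ nodes and is solvable if and only if $Y$ is,
and map any solution of $Y^-$ to a solution of $Y$.
\end{enumerate}
\end{definition}

Simulations compose. Tasks (S1) and (S2) describe an ordinary gap reduction, and
(S3) is what makes it reversible.

A labelling cannot certify that a cycle closes up. It can, however, certify that
a given configuration is absent. A \emph{pattern} is a connected network with a
distinguished node, its root. An \emph{occurrence} of it at a node $v$ is a map,
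not necessarily injective, that preserves types and coloured edges and sends the
root to $v$.

\begin{lemma}\label{views}
For every finite set of patterns there is a system whose labels, called
\emph{views}, each \emph{declare} some of the patterns, such that the following
hold.
\begin{enumerate}
\item Every network has a solution, computable in polynomial time, in which each
node declares exactly the patterns that occur at it.
\item In any labelling, if a pattern has an occurrence at $v$ with no blank node
and no faulty edge, then $v$ declares it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ bound the number of nodes in a pattern. Degrees are bounded, so a fixed
finite set of \emph{names} suffices to name the nodes of any network in such a
way that distinct nodes within distance $2m$ have distinct names.

A view is a table $\tau$ indexed by the words of length at most $m$ over
$G\cup G^{-1}$. Each entry is a pair (name, type) or is undefined. The view is
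admissible for a type $a$ if the entry of the empty word is defined and has type
$a$. Across an edge of colour $g$, the views $\tau$ at the tail and $\tau'$ at
the head must satisfy $\tau(gw)=\tau'(w)$ and $\tau'(g^{-1}w)=\tau(w)$ for all
$|w|<m$. A view declares a pattern if every word of length at most $m$ that can
be traced in the pattern from its root has a defined entry, with the type of its
endpoint, and words with the same endpoint have equal entries.

For (1), let the entry of $w$ at $v$ be the name and type of $vw$. Two defined
entries at $v$ are then equal exactly when the two words lead to the same node.
For (2), induction on $|w|$ along the occurrence shows that the entry of $w$ at
$v$ equals the entry of the empty word at $vw$.
\end{proof}

Our gadgets will replace each node by a copy of an expander.

\begin{definition}[cell, thick subgraph]
A \emph{cell} is a set $Q$ of at least $40$ \emph{addresses}, with permutations
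$q\mapsto qh$ for $h\in H$, in which every $Z\subseteq Q$ spans at most
$|H||Z|(|Z|/|Q|+1/20)$ edges. Each address has $2|H|$ edge-ends. For
$0<\theta\le1/100$, a subgraph is \emph{$\theta$-thick} if it contains at least
a $1-\theta$ fraction of all edges and each of its vertices keeps at least
$9/10$ of its edge-ends.
\end{definition}

\begin{lemma}\label{thick}
A $\theta$-thick subgraph has at least $(1-\theta)|Q|$ vertices, and the
intersection of two such subgraphs is connected. If a fraction $f\le\theta/41$
of the edges is marked, then one can delete a set $Z$ of at most $20f|Q|$
addresses so that the unmarked edges among the others form a $\theta$-thick
subgraph.
\end{lemma}

\begin{proof}
The first claim holds because each vertex is the tail of $|H|$ edges. In the
intersection of two thick subgraphs, every vertex keeps $8/10$ of its edge-ends.
A component $C$ thus spans at least $\frac8{10}|H||C|$ edges, which forces
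$|C|\ge\frac34|Q|$. So there is only one component.

For the last claim, repeatedly delete an address at which more than $|H|/5$
edge-ends are marked or lead to deleted addresses. At any time the deleted set
$Z$ satisfies
\[
|H||Z|/5\le 2f|H||Q|+|H||Z|\,(|Z|/|Q|+1/20).
\]
If $|Z|\le|Q|/20$, this gives $|Z|\le20f|Q|\le|Q|/40$. Since $|Q|\ge40$, one
more deletion keeps $|Z|\le|Q|/20$. So $|Z|\le20f|Q|$ throughout. At most
$f|H||Q|+2|H||Z|\le41f|H||Q|$ edges are lost.
\end{proof}

\begin{definition}[design]\label{design}
A \emph{design} for a system $\cS$ over $(G,T)$ consists of the following.
\begin{itemize}
\item A cell $(Q,H)$ and a thickness parameter $\theta$.
\item An integer $\ell$ and, for each $g\in G$, a \emph{link colour}
$\hat g\notin H$ and injections $o_g,i_g:[\ell]\to Q$. Distinct colours with the
same link colour must have disjoint $o$-images and disjoint $i$-images.
\item A \emph{data system} $\cD$, whose colours are those in $H$ and the link
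colours, and a type $a^q$ of $\cD$ for all $a\in T$ and $q\in Q$. The type $a^q$
determines $q$. If $a\ne b$, then $a^q\ne b^q$ for at least half of all $q$.
\end{itemize}
The \emph{expansion} of a network $X$ has a node $(v,q)$ of type $a^q$ for each
node $v$ of type $a$ and each $q\in Q$. It has the \emph{cell edges}
$(v,q)\to(v,qh)$ of colour $h$. For each edge $(v,g)$ of $X$, it has the $\ell$
\emph{links} $(v,o_g(j))\to(vg,i_g(j))$ of colour $\hat g$.

A \emph{sheet} of type $a$ is a $\theta$-thick subgraph in which each address
$q$ has type $a^q$. A \emph{$g$-bridge} consists of disjoint copies of two
sheets, together with the links from $o_g(j)$ in the first to $i_g(j)$ in the
second for at least $3\ell/4$ indices $j$. We require two conditions.
\begin{enumerate}
\item[(D1)] A solution of any network $X$ can be turned, in polynomial time,
into a $\cD$-solution of its expansion.
\item[(D2)] Every $\cD$-solution of a sheet of type $a$ has a \emph{value},
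which is a label of $\cS$ admissible for $a$. Solutions of two sheets of the
same type that agree on their common addresses have the same value. In any
$\cD$-solution of a $g$-bridge, the two values satisfy the relation of $\cS$ for
$g$ and the two types.
\end{enumerate}
\end{definition}

Given a design, we define a system $\cD^*$ with the colours and types of $\cD$.
Apply Lemma~\ref{views} to all sheets and bridges, with all choices of root. A
label of $\cD^*$ consists of a view and a label of $\cD$, its \emph{data}. A
node is \emph{active} if it declares some pattern. An edge is \emph{active} if
its tail declares a pattern whose root has an outgoing edge of that colour. The
conditions on views are imposed everywhere, and the conditions of $\cD$ are
imposed only at active nodes and edges. Note that $\cD^*$ depends on $\cS$ only
through $G$, $T$ and the three items listed in the definition.

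\begin{lemma}\label{subst}
Let $X^+$ be the expansion of $X$. Then $\cD^*$ simulates $\cS$ with shrinkage
$2/|Q|$, and the labelling of $X$ in (S2) has the following properties.
\begin{enumerate}
\item Let $f_v$ be the fraction of faulty cell edges over $v$, and call $v$
\emph{good} if $f_v\le\theta/41$. A good node is not blank. It has a set $Z_v$
of at most $20f_v|Q|$ addresses that includes every $q$ with $(v,q)$ blank. An
edge $(v,g)$ between good nodes is faulty only if more than $\ell/4$ of its
links are \emph{lost}, that is, are faulty, start in $Z_v$, or end in $Z_{vg}$.
\item If $\cD$ has $\gamma$ colours, then
$\delta'\le\bigl(82\gamma/\theta+164\gamma^2|Q|/(\ell|G|)\bigr)\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Task (S1) follows from (D1) and Lemma~\ref{views}(1). By Lemma~\ref{views}(2),
every labelling has the following property:
\begin{quote}
$(*)$ if an occurrence of a sheet or bridge has no faulty edge, then all its
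nodes and edges are active, and so its data form a $\cD$-solution of that
pattern.
\end{quote}

For (S3), consider all occurrences of sheets in an arbitrary network $Y$.
Suppose that two of them share a node. This node has the same address in both.
The intersection of the two thick subgraphs is connected, and edges are partial
injections, so the two occurrences coincide on all common addresses. These are
more than half of $Q$, so the two sheets have the same type. Any three thick
subgraphs have a common address. Hence sharing a node is an equivalence relation
on occurrences of sheets. Each class has a well-defined type, contains at most
one node with each address, and contains at least $|Q|/2$ nodes. Different
classes are disjoint.

Let the classes be the nodes of $Y^-$. Put an edge of colour $g$ from $K$ to
$K'$ if some $g$-bridge occurs with its first sheet in $K$ and its second in
$K'$. Any two $g$-bridges use a common index $j$. If both start in $K$, or both
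end in $K'$, then they share the link with this index, and so they join the same
two classes. Thus $Y^-$ is a network, and $|Y^-|\le2|Y|/|Q|$.

Given a solution of $Y^-$, apply (D1). Give the node of $Y$ with address $q$ in
class $K$ the data of $(K,q)$, give nodes outside all classes arbitrary data,
and use the views of Lemma~\ref{views}(1). Every active node or edge lies in an
occurrence of a sheet or bridge, so it corresponds to a node or edge of the
expansion of $Y^-$. This is therefore a solution of $Y$. Conversely, given a
solution of $Y$, property $(*)$ and (D2) give each class a well-defined value,
and these values solve $Y^-$.

For (S2), leave the nodes that are not good blank. For a good node $v$, mark the
faulty cell edges and apply Lemma~\ref{thick}. This yields $Z_v$ and a sheet
with no faulty edges. Label $v$ with the value of its data. If at most $\ell/4$
links of an edge between good nodes are lost, then the other links form a bridge
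with the two sheets. By $(*)$ and (D2), the edge is not faulty. This proves (1).

There are $\delta\gamma|Q||X|$ faulty pairs in $X^+$, so
$\sum_vf_v\le\delta\gamma|X|$. At most $41\delta\gamma|X|/\theta$ nodes are not
good, and each of them is involved in at most $2|G|$ pairs. The number of lost
links between good nodes is at most
$\delta\gamma|Q||X|+40\gamma|Q|\sum_vf_v\le41\gamma^2\delta|Q||X|$. Now (2)
follows from (1).
\end{proof}

The simplest designs are the \emph{copy designs}. Given a cell and links, take
$\theta=1/100$ and $a^q=(q,a)$. The data at a node of type $(q,a)$ is a label of
$\cS$ admissible for $a$. Cell edges require equal data. A link of colour
$\hat g$ that leaves an address in the image of $o_g$ requires the relation of
$\cS$ for $g$, and other links are unconstrained. Conditions (D1) and (D2) are
immediate.

\section{Gap amplification and self-simulation}\label{amp}

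\subsection{Schemes and frames}

The views in $\cD^*$ are much larger than the cell, while the cell used in
composition is much larger than the labels it encodes. To escape this circle, we
cut labels into many slices and treat all slices in parallel. The size of the
cell will then depend on the width of one slice, and not on the number of
slices.

Fix the five-element set
$P=\{\mathsf{start},\mathsf{step},\mathsf{read},\mathsf{nand},\mathsf{check}\}$.

\begin{definition}[scheme, frame]
A \emph{scheme} $\cS$ of \emph{length} $n$ and \emph{format} $(G,B)$, where $G$
and $B$ are finite sets, consists of a finite set $T$ of types, a non-empty
finite set $S$ of \emph{scalars}, and sets
\[
\nu(a,s,i)\subseteq P\times B^4,\qquad \eta_g(a,s,a',s')\subseteq B^2
\]
for $a,a'\in T$, $s,s'\in S$, $i\in[n+1]$ and $g\in G$. A \emph{frame} $\fr$
consists of a set $I=[N]$ of \emph{slices}, with $N>n$, three maps
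$\pi_1,\pi_2,\pi_3:I\to I$, and a map $p:I\to P$.

Together they define a system $\cS[\fr]$ over $(G,T)$. Its labels are the pairs
$(s,b)\in S\times B^I$. Such a label is admissible for $a$ if
\[
\bigl(p(i),b(i),b(\pi_1i),b(\pi_2i),b(\pi_3i)\bigr)\in\nu(a,s,\min(i,n+1))
\quad\text{for all } i\in I.
\]
An edge of colour $g$, from type $a$ with label $(s,b)$ to type $a'$ with label
$(s',b')$, requires $(b(i),b'(i))\in\eta_g(a,s,a',s')$ for all $i\in I$.
\end{definition}

The format puts no restriction on the scalars. Any condition on types and
scalars alone can be imposed by making the relevant sets $\nu$ and $\eta$ empty.
The conditions at a node or edge can be switched off by making them full. This
gives the following.

\begin{observation}\label{obs}
Suppose that the data system of a design is obtained from a scheme and a frame,
and that the cell, the links and the types $a^q$ do not depend on the frame.
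Then $\cD^*$ is obtained from the same frame and a scheme of the same length and
format, in which the view is part of the scalar. This scheme does not depend on
the frame. In particular, this applies to copy designs for $\cS[\fr]$.
\end{observation}

\subsection{Powering and degree reduction}

\begin{lemma}\label{power}
For every $G$ there is $c>0$ with the following property. For all $B$ and
$t\ge40$ there are a format $(G',B')$ with $|G'|\ge40$ and numbers $K,M$ such
that every scheme $\cS$ of format $(G,B)$ has an associated scheme $\cS^t$ of
format $(G',B')$ and the same length, satisfying the following.
\begin{enumerate}
\item The type set of $\cS^t$ depends on $\cS$ only through its type set $T$,
and has $M|T|^K$ elements.
\item For every frame $\fr$, the system $\cS^t[\fr]$ simulates $\cS[\fr]$ with
shrinkage $2$ and $\delta\ge c\min(t\delta',1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
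Let the alphabet $A$ consist of $G$, of $d$ new letters, and of formal inverses
of all these letters.

\emph{The design.} Let $Q=[t]\times A^t$. Identify $Q$ with a cyclic group and
let $H=Q$ act by translation. There is then exactly one edge for each ordered
pair of addresses, so $Q$ is a cell. Each $g\in G$ gets its own link colour. Let
$o_g$ enumerate the addresses $(i,w)$ with $i<t$ and $w_{i+1}=g$, and let $i_g$
send the index of $(i,w)$ to $(i+1,w)$. Then
$\ell=(t-1)|A|^{t-1}\ge|Q|/(2|A|)$. Let $\cD^*$ come from the copy design.

\emph{Bundling.} Let $G'=\{2,\ldots,2t\}\times A^{2t}$. We say that the pair of
addresses $((i,w),(j,w'))$ \emph{belongs to} the colour $(i+j,u)\in G'$, where
\[
u=w_1\cdots w_i\;(w'_j)^{-1}\cdots(w'_1)^{-1}\;w_{i+1}\cdots w_t\;
w'_{j+1}\cdots w'_t .
\]
For all $i,j\in[t]$ with $i+j=m$, exactly one pair with first coordinates $i$
and $j$ belongs to a given colour $(m,u)$.

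A type of $\cS^t$ is a tuple $(a_q)_{q\in Q}\in T^Q$ together with a set
$\Lambda\subseteq G\times[\ell]$. A network $Y$ with these types and with
colours $G'$ has an \emph{unbundling}, which is a network of $\cD^*$. It has a
node $(x,q)$ of type $(q,a_q)$ for each node $x$ of $Y$ and each $q\in Q$. It
has a link $(x,o_g(j))\to(x,i_g(j))$ for each $(g,j)$ in the set $\Lambda$ of
$x$. For each edge $x\to y$ of $Y$ and each pair $(q,q')$ that belongs to its
colour, it has a cell edge $(x,q)\to(y,q')$ of colour $q'-q$. Each pair belongs
to one colour only, so these maps are partial injections.

A label of $x$ is a tuple of $\cD^*$-labels for the nodes $(x,q)$. It is
admissible if all its entries are admissible and satisfy the links inside $x$.
An edge of $Y$ requires the relations of all the cell edges it creates. By
Observation~\ref{obs}, this defines a scheme $\cS^t$, with $B'=B^Q$, and (1)
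holds. The solutions of $Y$ are exactly the solutions of its unbundling. So
Lemma~\ref{subst} gives (S3), with shrinkage $|Q|\cdot2/|Q|=2$.

\emph{Task (S1).} Let $X$ have node set $V$. Extend each $g\in G$ to a
permutation of $V$, and let the new letters act as in Theorem~\ref{expander}.
The average of all letters of $A$ then has norm at most $\lambda<1$ on functions
of mean zero, where $\lambda$ depends only on $|G|$. For $q=(i,w)$ write
$x\cdot q=xw_1\cdots w_i$.

The network $X^+$ has node set $V$. Its edge of colour $(m,u)$ leads from $x$ to
$xu_1\cdots u_m$. In the type of $x$, the entry $a_q$ is the type of $x\cdot q$
in $X$, and $\Lambda$ consists of the pairs $(g,j)$ such that
$(x\cdot o_g(j),g)$ is an edge of $X$. The map $(x,q)\mapsto(x\cdot q,q)$ is an
isomorphism from the unbundling of $X^+$ to the expansion of $X$. This gives
(S1).

\emph{Task (S2).} A labelling of $X^+$ with error $\delta$ is a labelling of the
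expansion in which a link is faulty only if both its ends are blank. Apply
Lemma~\ref{subst}(1). Let $\beta=\min(1/4100,\,1/(320|A|))$, let
$F=\{v:f_v>\beta\}$, and let $\varphi=|F|/|V|$. Nodes outside $F$ are good, and
an edge between two of them has at most $40\beta|Q|\le\ell/4$ lost links. Hence
$\delta'\le2\varphi$. We may assume that $\varphi>0$.

Choose an edge $(x,(m,u))$ of $X^+$ uniformly at random. Let $N$ count the cell
edges created by it that are faulty and lie over a node of $F$. If $N>0$, then
the chosen edge is faulty. Every cell edge is created by exactly one edge of
$X^+$, so
\[
\mathbb E N\ge\frac{\beta|F||Q|^2}{|V|(2t-1)|A|^{2t}}\ge\frac{\beta t\varphi}2 .
\]
Moreover, $N$ is at most the number of $i\in[t]$ with $xu_1\cdots u_i\in F$.
These points form a stationary random walk, and two of them at distance $j$ both
lie in $F$ with probability at most $\varphi(\varphi+\lambda^j)$. Hence
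$\mathbb EN^2\le t\varphi\,(1+t\varphi+2/(1-\lambda))$. By the Cauchy--Schwarz
inequality,
\[
\delta\ge\frac{(\mathbb EN)^2}{\mathbb EN^2}
\ge\frac{\beta^2\,t\varphi}{4\,(1+t\varphi+2/(1-\lambda))}
\ge c\min(t\delta',1)
\]
for a constant $c>0$ that depends only on $|G|$.
\end{proof}

\begin{lemma}\label{degree}
There are an absolute set $G_1$ and an absolute constant $C_1$ with the
following property. For every scheme $\cS$ of format $(G',B')$ with $|G'|\ge40$
and type set $T$, there is a scheme $\cS'$ of format $(G_1,B')$, with the same
length and with type set $G'\times T$, such that $\cS'[\fr]$ simulates
$\cS[\fr]$ with shrinkage $1/20$ and $\delta'\le C_1\delta$ for every frame
$\fr$.
\end{lemma}

\begin{proof}
Take the cell given by Theorem~\ref{expander} on $Q=G'$. Let $\ell=1$, let
$o_g(1)=i_g(1)=g$, and use a single link colour. The copy design has $d+1$
colours, and $|Q|/(\ell|G'|)=1$. Apply Lemma~\ref{subst} and
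Observation~\ref{obs}.
\end{proof}

\subsection{Composition}

The last step returns to an absolute format. We first move all scalars into the
slices, using the frame as the wiring of a circuit that checks them.

\begin{lemma}\label{flat}
For all finite sets $G$, $B$ and $\Gamma$ there are a finite set $U$, a
non-empty relation $\rho\subseteq P\times(\Gamma\cup\{*\})\times U^4$, and
relations $E_g\subseteq U^2$ for $g\in G$, with the following property. For a
set $T\subseteq\Gamma^n$ and a frame $\fr$, let $\cU[\fr]$ be the system over
$(G,T)$ with labels $u\in U^I$ in which
\begin{itemize}
\item $u$ is admissible for $a$ if
$(p(i),a_i,u(i),u(\pi_1i),u(\pi_2i),u(\pi_3i))\in\rho$ for all $i\in I$, where
$a_i=*$ for $i>n$;
\item an edge of colour $g$ requires $(u(i),u'(i))\in E_g$ for all $i\in I$.
\end{itemize}
Then, for every scheme $\cS$ of length $n$, format $(G,B)$ and type set $T$,
there is a frame $\fr$ such that $\cU[\fr]$ simulates $\cS[\fr]$ with $X^+=X$,
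$Y^-=Y$ and $\delta'\le\delta$.
\end{lemma}

We also need an assignment tester laid out on a cell.

\begin{lemma}\label{layout}
For every $r$ there are finite sets $H$ and $B_0$, a number
$0<\theta\le1/100$, and maps $\bit_1,\ldots,\bit_r:B_0\to\{0,1\}$ with the
following property. For every finite set $\Omega$ and every non-empty
$\sigma\subseteq\Omega^r$, there are a cell $(Q,H)$, a code
$e:\Omega\to\{0,1\}^Q$ whose distinct words agree on at most half of $Q$, a
subset of $B_0$ for each address, and a binary relation on $B_0$ for each edge,
such that the following hold.
\begin{enumerate}
\item For each $\omega\in\sigma$ there is a map $b:Q\to B_0$ that meets all
address and edge conditions and has $\bit_j(b(q))=e(\omega_j)_q$ for all $j$ and
$q$.
\item If a map $b$ on a $\theta$-thick subgraph $W$ meets all conditions inside
$W$, then there is $\omega\in\sigma$ such that at least $0.99|Q|$ addresses $q$
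lie in $W$ and have $\bit_j(b(q))=e(\omega_j)_q$ for all $j$.
\end{enumerate}
\end{lemma}

These two lemmas are proved in Appendices~\ref{appA} and~\ref{appB}. The order of
the quantifiers in the next lemma is essential: $Q$ is chosen before $n$, and
$\cC$ is chosen before $\cS'$.

\begin{lemma}\label{compose}
There are an absolute format $(G_0,B_0)$ with $|G_0|\ge2$ and an absolute
constant $C_2$ with the following property. For all finite sets $B'$ and
$\Gamma$ there is a finite set $Q$ such that, for all $n$ and
$T'\subseteq\Gamma^n$, there is a scheme $\cC$ of length $n$, format $(G_0,B_0)$
and type set $Q\times\{0,1\}^n$ satisfying the following. For every scheme
$\cS'$ of length $n$, format $(G_1,B')$ and type set $T'$, there is a frame
$\fr$ such that $\cC[\fr]$ simulates $\cS'[\fr]$ with shrinkage $1/20$ and
$\delta'\le C_2\delta$.
\end{lemma}

\begin{proof}
Take $U$, $\rho$ and $E_g$ from Lemma~\ref{flat} for $G_1$, $B'$ and $\Gamma$.
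Let $\sigma$ consist of the tuples
\[
\bigl(p,\ a,\ u_0,u_1,u_2,u_3,\ (u_g)_{g\in G_1}\bigr)
\]
whose first six entries form a tuple of $\rho$ and in which, for each $g$,
either $(u_0,u_g)\in E_g$ or $u_g$ is a new symbol $\bot$. Apply
Lemma~\ref{layout} to $\sigma$. The arity $r=6+|G_1|$ is absolute, and hence so
are $H$, $B_0$ and $\theta$. The cell $Q$ depends only on $B'$ and $\Gamma$. We
name the $r$ bits of an element of $B_0$ after the entries of the tuple. Let
$G_0$ be the disjoint union of $H$ and $G_1$.

We define a design for $\cU[\fr]$. Each $g\in G_1$ is its own link colour, and
its links join every address to the same address, so $\ell=|Q|$. For $a\in T'$
put $a^q=(q,(e(a_i)_q)_{i\le n})$. Distinct types differ in some letter, and
hence at half of the addresses. The data at a node of type $(q,z)$ is a map
$b:I\to B_0$. It is admissible if the following hold in every slice $i$.
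\begin{itemize}
\item The element $b(i)$ meets the condition of address $q$.
\item Its $p$-bit is $e(p(i))_q$. Its $a$-bit is $z_i$ if $i\le n$, and is
$e(*)_q$ otherwise.
\item For $j=1,2,3$, its $u_j$-bit equals the $u_0$-bit of $b(\pi_ji)$.
\end{itemize}
A cell edge requires its relation from Lemma~\ref{layout} in every slice. A link
of colour $g$ requires, in every slice, that the $u_g$-bit of its tail equal the
$u_0$-bit of its head. These conditions form a scheme of format $(G_0,B_0)$ that
does not depend on $\fr$.

For (D1), take a solution of a network of $\cU[\fr]$. Each node and slice give a
tuple of $\sigma$, in which $u_g$ is read from the head of the outgoing
$g$-edge, and is $\bot$ if there is no such edge. Apply Lemma~\ref{layout}(1) in
each slice.

For (D2), take a solution of a sheet of type $a$. Lemma~\ref{layout}(2) gives a
tuple of $\sigma$ for each slice $i$. Let $u(i)$ be its $u_0$-entry, and let $u$
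be the value. Codewords that agree on more than half of $Q$ are equal. It
follows that the first two entries of the tuple are $p(i)$ and $a_i$, and that
its $u_j$-entry is $u(\pi_ji)$ for $j=1,2,3$, since the relevant codewords agree
on at least $0.98|Q|$ addresses. So $u$ is admissible for $a$. For the same
reason, solutions of two sheets that agree on their common addresses have the
same value. In a $g$-bridge with values $u$ and $u'$, the codewords of the first
sheet's $u_g$-entry in slice $i$ and of $u'(i)$ agree on at least
$(0.75-0.02)|Q|$ addresses. This entry is therefore $u'(i)$, and
$(u(i),u'(i))\in E_g$.

Let $\cC$ be the scheme for $\cD^*$ given by Observation~\ref{obs}. By
Lemma~\ref{subst}, $\cC[\fr]$ simulates $\cU[\fr]$ for every frame, with
shrinkage $1/20$ and $\delta'\le C_2\delta$ for an absolute $C_2$. Given $\cS'$,
choose $\fr$ by Lemma~\ref{flat} and compose the two simulations.
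\end{proof}

\section{Main result}\label{mainsec}

We need two more lemmas. The first encodes a search problem in a system, with no
gap. The second passes from systems to predicates.

\begin{lemma}\label{grid}
For every $\cl{NP}$ search problem $R$ there is a system $\cG$ with two colours
such that the following hold.
\begin{enumerate}
\item Solvability of networks can be decided in polynomial time with an oracle
for $L_R$, and solutions can be found in polynomial time with an oracle for $R$.
If $R$ is total, then every network is solvable.
\item From $x$ one can compute in polynomial time a network $X_x$ that is
solvable if $x\in L_R$, and any solution of which yields a witness for $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf M$ be a deterministic machine that works on a tape segment with
marked ends. The tape has an input track over $\{0,1,\Box\}$ and a guess track
over $\{0,1\}$. The machine checks that the input track has the form
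$x\Box\cdots\Box$ and has length at least $s(|x|)$, where the polynomial $s$
leaves enough room for a witness and its verification. If not, it accepts.
Otherwise it accepts exactly when the guess track begins with the encoding of a
witness for $x$. Using a counter, we arrange that the running time is polynomial
in the length of the segment and depends only on the input track.

The colours are $\mathsf e$ (east) and $\mathsf n$ (north). A type consists of
an input letter and a subset of the four \emph{flags} left, right, bottom and
top. An $\mathsf e$-edge is \emph{proper} if its tail is not flagged right, its
head is not flagged left, and its two ends agree in their top and bottom flags.
Proper $\mathsf n$-edges are defined symmetrically. Components are taken with
respect to proper edges. An \emph{origin} is a node flagged left and bottom.

A node is \emph{regular} if it has a proper edge on every unflagged side and,
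when it is flagged neither right nor top, the paths $\mathsf{en}$ and
$\mathsf{ne}$ from it are proper and end at the same node. A node is regular
exactly when one of finitely many patterns occurs at it.

A component that consists of regular nodes and contains an origin $o$ is a
rectangular grid. Indeed, edges are injective, so the proper paths going east
and north from $o$ terminate. Say they have $w$ and $h$ nodes. By induction on
$i+j$, the node $o\,\mathsf e^i\mathsf n^j$ exists for $0\le i<w$ and
$0\le j<h$, and has the flags and proper edges of position $(i,j)$ in a
$w\times h$ grid. These nodes therefore exhaust the component. They are
distinct, because $i$ and $j$ are the distances to the left and bottom sides.

A label consists of a view for the above patterns, an \emph{activity} bit, a
\emph{token} bit for each side, and a \emph{tile}. The conditions on views are
imposed everywhere. The other conditions are as follows.
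\begin{itemize}
\item The two ends of a proper edge have equal activity bits and equal token
bits on that edge. Token bits on flagged sides are $0$.
\item At a node that declares one of the patterns, the sum of the token bits is
odd if and only if the node is an inactive origin.
\item At active nodes and on proper edges between them, the tiles obey the usual
tableau rules. On a grid, these say that the rows are successive configurations
of $\mathsf M$, with a halting configuration repeated, that the bottom row is
initial, with the input letters of its types and any guess, and that the
rejecting state does not appear.
\end{itemize}

Use the views of Lemma~\ref{views}(1). A component with no origin is solved by
making it inactive, with all tokens $0$. A component with a node $z$ that is not
regular is solved by making it inactive and taking as tokens the sum modulo $2$
of paths from its origins to $z$.

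The remaining components are grids. In any solution, all nodes of a grid declare
one of the patterns. The sum of all token bits of the grid is even, so its only
origin is active, and hence all its nodes are. Thus a grid is solvable exactly
when $\mathsf M$, for some guess, does not reject within the available rows. If
the input track is malformed, or if there are too few rows for $\mathsf M$ to
halt, then any guess works. Both conditions can be tested in polynomial time.
Otherwise the guesses that work are those that begin with a witness for $x$.
This proves (1). For (2), take a grid with input $x$ that is wide and tall
enough.
\end{proof}

\begin{lemma}\label{translate}
For every system $\cS$ with colour set $G$ and every $k\ge2$ there is a finite
set $\F$ of predicates, of arity at most two if $k\ge3$, such that the following
can be done in polynomial time.
\begin{enumerate}
\item Map an instance of $\MCk$ to a network that is solvable if and only if the
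instance is satisfiable, and map a solution to a satisfying assignment.
\item Map a network $X$ to an instance of $\MCk$ that is satisfiable if $X$ is
solvable, and map an assignment violating a fraction $\delta$ of its constraints
to a labelling of $X$ with error at most $8k|G|\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{ports} are the $m=2|G|$ pairs $(g,\mathrm{out})$ and
$(g,\mathrm{in})$. The two ports with the same $g$ are \emph{complementary}.

\underline{Case 1.} $k=2$. The domain contains all \emph{records}
$(g,a,x,a',x')$ in which $x$ and $x'$ are admissible for $a$ and $a'$ and
satisfy the relation for $g$. It also contains all sets of one or two ports
other than the complementary pairs. For each type $a$ there is a predicate $f_a$
with one argument per port. It holds if there is a label $x$, admissible for
$a$, such that every argument is a set containing its port, or is a record
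$(g,a,x,\cdot,\cdot)$ at the port $(g,\mathrm{out})$, or is a record
$(g,\cdot,\cdot,a,x)$ at the port $(g,\mathrm{in})$.

In an instance, regard the constraints as nodes and the variables that occur at
two complementary ports as edges. Every other variable that occurs can take as
its value the set of ports where it occurs. A variable that is an edge must hold
a record if the constraints at its ends are satisfied. This gives (1). Every
network arises in this way, with a new variable at each unused port. For (2),
leave the nodes of violated constraints blank. The error is at most $2\delta$.

\underline{Case 2.} $k\ge3$. Number the ports $1,\ldots,m$. We use binary
predicates $e_g$ for $g\in G$, binary predicates $c_{a,j}$ for types $a$ and
$1\le j<m$, and $k$ unary predicates. A \emph{slot} is an argument position of a
predicate. The two slots of $e_g$ correspond to the ports $(g,\mathrm{out})$ and
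$(g,\mathrm{in})$. A set of exactly $k$ slots is \emph{standard for $(a,j)$} if
it consists of the first slot of $c_{a,j}$ (if $j<m$), the second slot of
$c_{a,j-1}$ (if $j>1$), possibly the slot of port $j$, and unary slots.

The domain consists of \emph{live} values $(\Pi,x)$, where $\Pi$ is standard for
some $(a,j)$ and $x$ is admissible for $a$, and of \emph{dead} values $\Pi$,
which are the non-standard sets of at most $k$ slots. A predicate holds if the
set $\Pi$ of each argument contains that argument's slot and, when there are two
live arguments, their labels are equal (for $c_{a,j}$) or satisfy the relation
for $g$ and their types (for $e_g$).

Call a variable of an instance \emph{standard} if the slots it fills form a
standard set. It then fills each of them once, and it is live, with this set, in
every satisfying assignment. Every other variable can be made dead. The
constraints $c_{a,j}$ join the standard variables into paths along which $a$ is
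constant and $j$ increases. Regard these paths as nodes, and the constraints
$e_g$ between standard variables as edges. This is a network, and (1) follows.

For (2), represent each node by a path of $m$ variables and each edge by a
constraint $e_g$, and add unary constraints to make all variables standard.
There are at most $mk|X|$ constraints. Leave a node blank if one of its
variables is in a violated constraint. At most $2\delta mk|X|$ nodes are blank,
so the error is at most $4mk\delta$.
\end{proof}

\begin{theorem}\label{main}
For every $k\ge2$ there is $\eps>0$ such that, for every $\cl{NP}$ search
problem $R$, there is a finite set $\F$ of predicates on a finite domain with
the following properties.
\begin{enumerate}
\item[(a)] Satisfiability of instances of $\MCk$ can be decided in polynomial
time with an oracle for $L_R$. Satisfying assignments can be found in polynomial
time with an oracle for $R$. If $R$ is total, then every instance is
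satisfiable.
\item[(b)] From $x$ one can compute in polynomial time an instance $\I_x$ of
$\MCk$ that is satisfiable if $x\in L_R$. From any assignment that violates at
most an $\eps$ fraction of the constraints of $\I_x$, one can compute a witness
for $x$ in polynomial time.
\end{enumerate}
For $k\ge3$, all predicates are unary or binary. The set $\F$ can be computed
from $k$ and a verifier for $R$ with its time bound.
\end{theorem}

\begin{proof}
We construct a system that simulates itself and doubles the error. The choices
are made in the following order, each depending only on the earlier ones.

\begin{enumerate}
\item Take $(G_0,B_0)$ and $C_2$ from Lemma~\ref{compose}, $C_1$ from
Lemma~\ref{degree}, and $c$ from Lemma~\ref{power} for $G_0$. Put
$\delta_0=\min(1,c/(C_1C_2))$, and fix $t\ge\max(40,2/\delta_0)$.

\item Lemma~\ref{power} followed by Lemma~\ref{degree} turns any scheme $\cS$ of
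format $(G_0,B_0)$ into a scheme $\cS'$ of a fixed format $(G_1,B')$. Its type
set $T'$ depends only on the type set $T$ of $\cS$, and $|T'|=M'|T|^K$ for
constants $M'$ and $K$.

\item Let $\Gamma=\{0,1\}^{K+1}$, and take $Q$ from Lemma~\ref{compose} for $B'$
and $\Gamma$.

\item Take $\cG$ from Lemma~\ref{grid}, with type set $T_\cG$, and identify its
two colours with two elements of $G_0$. Choose $n$ so large that
\[
M'\bigl(|Q|2^n+|T_\cG|\bigr)^K\le2^{(K+1)n}.
\]
Let $T$ be the disjoint union of $Q\times\{0,1\}^n$ and $T_\cG$. The
corresponding set $T'$ can be identified with a subset of $\Gamma^n$.

\item Take the scheme $\cC$ from Lemma~\ref{compose} for $n$ and $T'$. Let $\cS$
be the scheme of length $n$, format $(G_0,B_0)$ and type set $T$ that behaves as
$\cC$ on the types in $Q\times\{0,1\}^n$ and as $\cG$ on the types in $T_\cG$.
The labels of $\cG$ are held in the scalars. Edges between the two kinds of node
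are unconstrained, as are edges of other colours between nodes of $\cG$.

\item Form $\cS'$ from $\cS$ as in step 2. It has type set $T'$, so
Lemma~\ref{compose} provides a frame $\fr$ for it.
\end{enumerate}

Now $\cC[\fr]$ simulates $\cS'[\fr]$, which simulates $\cS^t[\fr]$, which
simulates $\cS[\fr]$. So $\cC[\fr]$, which is a part of $\cS[\fr]$, simulates
$\cS[\fr]$. The shrinkage is $2/400<1/2$, and
\begin{equation}\label{double}
\delta\ \ge\ \delta_0\min(t\delta',1)\ \ge\ \min(2\delta',\delta_0).
\end{equation}
Let $\F$ be given by Lemma~\ref{translate} for $\cS[\fr]$, and put
$\eps=\delta_0/(10k|G_0|)$. This number does not depend on $R$, and all the
steps above are effective.

To prove (a), turn the given instance into a network by
Lemma~\ref{translate}(1). Any network of $\cS[\fr]$ splits into a network of
$\cG$ and a network $Y$ of $\cC[\fr]$, with no conditions between them. Treat
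the first by Lemma~\ref{grid}(1). Replace the second by $Y^-$, which is again a
network of $\cS[\fr]$ and has at most half as many nodes, and repeat until no
nodes remain. The instance is satisfiable if and only if all the networks of
$\cG$ met on the way are solvable. Their solutions are carried back by (S3).
There are logarithmically many rounds, so the total time is polynomial. If $R$
is total, then all these networks are solvable.

To prove (b), let $X_0$ be the network $X_x$ of Lemma~\ref{grid}(2), viewed as a
network of $\cS[\fr]$. Put $X_{j+1}=X_j^+$ for
$j<m=\lceil\log_2(|G_0||X_0|)\rceil$. Each step multiplies the size by at most a
constant, so $X_m$ has polynomial size. Let $\I_x$ be obtained from $X_m$ by
Lemma~\ref{translate}(2). It is satisfiable if $x\in L_R$.

An assignment violating at most an $\eps$ fraction of its constraints gives a
labelling of $X_m$ with error less than $\delta_0$. By (\ref{double}), each
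application of (S2) at least halves the error. We reach a labelling of $X_0$
with error less than $2^{-m}\le1/(|G_0||X_0|)$. This labelling is a solution,
and it yields a witness for $x$.
\end{proof}

\section{Application to the classification problem}\label{appl}

Fix $k\ge2$, and let $\eps$ be as in Theorem~\ref{main}. Equivalence below means
equivalence under polynomial-time Turing reductions.

\begin{corollary}\label{tfnp}
For every $R\in\cl{TFNP}$ there is a finite set $\F$ such that, for each
$1\le r\le1+\eps$, finding $r$-approximate solutions of $\MCk$ is equivalent to
$R$. This problem has a PTAS if and only if $R$ is solvable in polynomial time,
and it is not $\cl{APX}$-complete unless $\cl{NP}=\cl{coNP}$.
\end{corollary}

\begin{proof}
All instances are satisfiable, so an $r$-approximate solution violates at most
an $\eps$ fraction of the constraints. The equivalence and the claim about a
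PTAS now follow from Theorem~\ref{main}.

Suppose that {\sc Max 3-Sat} is $AP$-reducible to $\MCk$. By the PCP theorem
\cite{ALMSS}, there is $\eta>0$ such that it is $\cl{NP}$-hard to distinguish
satisfiable formulas from those in which at most a $1-\eta$ fraction of the
clauses can be satisfied. Given a large formula of one of these two kinds, guess
and check an assignment that satisfies all constraints of its image under the
reduction. One always exists, and it is optimal. The reduction turns it into a
$(1+o(1))$-approximate solution for the formula, whose value reveals which kind
the formula is. Both kinds therefore have short certificates, and
$\cl{NP}=\cl{coNP}$.
\end{proof}

For example, there is a fixed set of unary and binary predicates for which
approximating {\sc Max CSP} with three occurrences per variable, within any
sufficiently small ratio, is equivalent to factoring integers. The same holds
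with factoring replaced by a complete problem for $\cl{PLS}$, $\cl{PPA}$ or
$\cl{PPP}$. In all these problems the optimal value is simply the number of
constraints, so they also exhibit the separation of \cite{FJ} between estimation
and approximation inside {\sc Max CSP}.

\begin{corollary}\label{gap}
For every $L\in\cl{NP}$ there is a finite set $\F$ such that, for each
$0\le\delta\le\eps$, the language $L$ is equivalent to distinguishing
satisfiable instances of $\MCk$ from those in which every assignment violates
more than a $\delta$ fraction of the constraints. If $\cl P\ne\cl{NP}$, then for
some $\F$ all these gap problems are neither polynomial-time solvable nor
$\cl{NP}$-hard.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to a relation $R$ with $L_R=L$. If $x\notin L$, then by
(b) every assignment violates more than an $\eps$ fraction of the constraints of
$\I_x$. For the last claim, take $L$ from Ladner's theorem \cite{Lad}.
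\end{proof}

By contrast, the dichotomy of \cite{DJKK} comes with a simple test,
supermodularity on a chain. No test exists in the present setting.

\begin{corollary}
If $\cl P\ne\cl{NP}$, then no algorithm can, given $\F$, distinguish the case
where $\MCk$ is in $\cl{PO}$ from the case where it has no PTAS.
\end{corollary}

\begin{proof}
Given a Turing machine, let $R(x,y)$, for $|y|\le|x|$, say that the machine does
not halt on the empty input within $|x|$ steps or that $y$ satisfies the formula
$x$. Compute $\F$ by Theorem~\ref{main}. If the machine never halts, then $R$ is
total and trivial, and the problem is in $\cl{PO}$ by (a). If it halts, then by
(b) a PTAS would find satisfying assignments for all sufficiently long
satisfiable formulas.
\end{proof}

\appendix

\section{Moving scalars into slices}\label{appA}

\begin{proof}[Proof of Lemma~\ref{flat}]
An element of $U$ consists of a \emph{payload}, a \emph{counter} and a
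\emph{gate bit}. The payload has the following fields:
\begin{itemize}
\item a letter of $\Gamma\cup\{*\}$ and an element $b\in B$;
\item a bit $m$, and a bit $m_g$ for each $g\in G$;
\item a set $\nu\subseteq P\times B^4$, and a set $\eta_g\subseteq B^2$ for each
$g\in G$.
\end{itemize}
Write payloads as strings of $\mu$ bits. The counter is an element of $[\mu]$.

We describe $\rho$ as a condition on a slice $i$. The letter must equal $a_i$.
The fields $\nu$ and $\eta_g$ must equal those of slice $\pi_3i$. The tuple
$(p(i),b(i),b(\pi_1i),b(\pi_2i),b(\pi_3i))$ must lie in the field $\nu$.
Finally, the instruction $p(i)$ must be obeyed:
\begin{itemize}
\item[] $\mathsf{start}$: the counter is $1$;
\item[] $\mathsf{step}$: the counter is one more than that of slice $\pi_1i$;
\item[] $\mathsf{read}$: the gate bit is the $j$th payload bit of slice
$\pi_1i$, where $j$ is the counter of slice $\pi_2i$;
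\item[] $\mathsf{nand}$: the gate bit is the NAND of those of slices $\pi_1i$
and $\pi_2i$;
\item[] $\mathsf{check}$: the gate bit of slice $\pi_1i$ is $1$.
\end{itemize}
The relation $E_g$ says that the bit $m_g$ of the tail equals the bit $m$ of the
head, and that their two fields $b$ form a pair in the field $\eta_g$ of the
tail. All of this depends only on $G$, $B$ and $\Gamma$.

Now let $\cS$ be given. Choose $L\ge n+1$ and distinct non-zero strings
$\langle a,s\rangle\in\{0,1\}^L$ for all types $a$ and scalars $s$. Take a NAND
circuit that reads the payloads of slices $1,\ldots,L$ and accepts exactly when
there are $a$ and $s$ such that the following hold.
\begin{enumerate}
\item The letters of the first $n$ slices spell $a$, and the bits $m$ spell
$\langle a,s\rangle$.
\item The field $\nu$ of slice $i$ is $\nu(a,s,i)$ for all $i\le n+1$.
\item For each $g$, either the bits $m_g$ are all $0$, or they spell some
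$\langle a',s'\rangle$ and the field $\eta_g$ is $\eta_g(a,s,a',s')$ in all
slices $i\le n+1$.
\end{enumerate}
The scheme $\cS$ does not depend on a frame, so neither does this circuit.

We build the frame from the circuit. Put $\pi_3i=\min(i,n+1)$. Slice $1$ has the
instruction $\mathsf{start}$. Slices $2,\ldots,\mu$ have $\mathsf{step}$, with
$\pi_1i=i-1$, so slice $j\le\mu$ has counter $j$. Next come one $\mathsf{read}$
slice for each input of the circuit, one $\mathsf{nand}$ slice for each gate,
and one $\mathsf{check}$ slice for the output, with $\pi_1$ and $\pi_2$
following the wires. Add $\mathsf{start}$ slices until $N\ge L$. Unspecified
values of $\pi_1$ and $\pi_2$ are arbitrary.

In a label of $\cU[\fr]$ that is admissible for $a$, the circuit accepts. The
label therefore determines a scalar $s$ and a map $b\in B^I$, and its field
$\nu$ in every slice $i$ is $\nu(a,s,\min(i,n+1))$. So $(s,b)$ is admissible for
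$a$ in $\cS[\fr]$. If an edge of colour $g$ satisfies $E_g$ in all slices, then
the bits $m_g$ of its tail spell the non-zero string $\langle a',s'\rangle$ of
its head. The edge then satisfies the relation of $\cS[\fr]$. This proves
$\delta'\le\delta$.

Conversely, take a solution for $\cS[\fr]$. At each node, fill in the letters,
the map $b$, the fields $\nu$, and the string $\langle a,s\rangle$ padded with
zeros. For each outgoing $g$-edge, copy the bits $m$ of its head into $m_g$ and
fill in the corresponding $\eta_g$. If there is no such edge, use zeros and the
full relation. Evaluating the circuit gives the counters and gate bits. The
result is a solution for $\cU[\fr]$.
\end{proof}

\section{Assignment testers on a cell}\label{appB}

\begin{proof}[Proof of Lemma~\ref{layout}]
Encode $\Omega$ by a Hadamard code of length $\ell$, so that distinct words
agree in exactly half of the positions. Let $\Phi\subseteq\{0,1\}^{r\ell}$
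consist of the concatenated codewords of the tuples in $\sigma$. Apply
Theorem~\ref{tester} to $\Phi$, and repeat each constraint $40\ell$ times. Let
$Q$ be the resulting list of constraints. Fix a map $\iota:Q\to[\ell]$ with
fibres of equal size, and let $e(\omega)_q$ be position $\iota(q)$ of the
Hadamard codeword of $\omega$.

Let $B_0=\Sigma_0^{r+2}$, so that each address has $r+2$ \emph{registers}. For
$j\le r$, register $j$ of $q$ holds the input variable at position $\iota(q)$ of
block $j$, and $\bit_j$ reads it. The last two registers hold the two variables
of the constraint $q$. The condition at $q$ says that this constraint is
satisfied and that all registers holding input variables have Boolean values.

For each variable, join the registers that hold it by the $d$ permutations of
Theorem~\ref{expander}, and require equality along these edges. They induce a
directed multigraph on $Q$ in which all in-degrees and out-degrees equal
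$(r+2)d$. By Hall's theorem, it splits into $(r+2)d$ permutations. Add $39(r+2)$
copies of the $d$ permutations of Theorem~\ref{expander} on $Q$, with no
conditions. Then $|H|=40(r+2)d$, and a set $Z$ spans at most
\[
|H||Z|/40+|H||Z|\,(|Z|/|Q|+1/40)
\]
edges. So $Q$ is a cell. Part (1) follows from the completeness of the tester.

For (2), extend $b$ to $Q$ arbitrarily, keeping input variables Boolean. At most
$\theta|H||Q|$ equality edges fail. Give each variable its most frequent value.
Any other value is held by at most half of the variable's registers, so the
number of registers holding it is at most the number of failing edges incident
with them. Hence at most $2\theta|H||Q|$ registers deviate from the chosen
values.

Call an address \emph{spoiled} if it lies outside $W$ or has a deviating
register. At most a fraction $\theta'=(2|H|+1)\theta$ of the addresses are
spoiled, and the chosen values satisfy the constraints of all other addresses.
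By Theorem~\ref{tester}, their input part is within relative distance
$\theta'/\eps_0$ of the encoding of some $\omega\in\sigma$. It therefore agrees
with this encoding in all $r$ blocks at all but an $r\theta'/\eps_0$ fraction of
the positions in $[\ell]$. It remains to choose $\theta$ so that
$\theta'(1+r/\eps_0)\le1/100$. This choice depends only on $r$.
\end{proof}

\end{document}
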